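\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{enumerate}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{expl}[theo]{Example}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\wt}{wt}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Mt}{\widetilde{\mathcal{M}}}
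\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}

\begin{document}

\title[Multiplicities of the nilpotent cone]{Multiplicities of the nilpotent cone and the Langlands dual group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}\noindent
We attach to every irreducible component of the nilpotent cone of a reductive group a virtual representation of the Langlands dual group, whose dimension is the multiplicity of the component. We deduce the smallest multiplicity and the greatest common divisor of all multiplicities, for every simple type, degree and genus at least two. For Mukai systems we find the greatest common divisor in every fiber and the smallest multiplicity in the nilpotent cone.
\end{abstract}

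\maketitle

\section{Introduction}

Let $C$ be a smooth projective curve of genus $g\geq 2$ and $G$ a connected reductive group. A $G$-Higgs bundle consists of a principal $G$-bundle $E$ on $C$ and a section $\phi$ of $\ad(E)\otimes\omega_C$. For $d\in\pi_1(G)$ let $\Mcal^d$ be the stack of $G$-Higgs bundles of degree $d$. Evaluating invariant polynomials on $\phi$ gives the \emph{Hitchin system} $h\colon\Mcal^d\to A$, and
\[ N^d:=h^{-1}(0) \]
is its \emph{nilpotent cone}. It is reducible and non-reduced. For an irreducible component $Z$ we write $\mult Z$ for the length of $N^d$ at the generic point of $Z$. We call $Z$ \emph{stable} if it contains a stable Higgs bundle.

If $G=\GL_n$ and $C$ lies on a K3 surface $S$, there is a compact counterpart. The \emph{Mukai system} maps a moduli space of one-dimensional sheaves on $S$ to the linear system $|nC|$, and its nilpotent cone is the fiber over $nC$. Donagi, Ein and Lazarsfeld showed that it degenerates to the Hitchin system \cite{DEL}. In rank two, genus two and odd degree, Hellmann found that its nilpotent cone has multiplicities $8$ and $2$ \cite{He}. These agree with the rank two computations of Thaddeus and Hitchin \cite{Th,Hi}.

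In higher rank, formulae are known for special families of components. The component on which $\phi=0$ goes back to \cite{BNR}. Hausel and Hitchin treat the components attached to very stable Higgs bundles \cite{HH}. In type $(1,\ldots,1)$ their answer is the dimension of a tensor product of exterior powers of $\C^n$, a fact they explain by mirror symmetry. Components of constant Jordan type $(n-1,1)$ are treated in \cite{CC}. For an arbitrary component, the best result we know is due to Bai and Fang: for $\GL_n$ in coprime degree, and for the corresponding Mukai systems, no component is reduced \cite{BF}.

Our first result shows that representations of the Langlands dual group $\check G$ govern \emph{all} multiplicities, for every $G$. We regard $d$ as a character of the center of $\check G$. Let $R(\check G)_d$ be the group of virtual representations with this central character. It has a basis of irreducible representations $V^\mu$, where $\mu$ runs through the dominant coweights of $G$ of class $d$. Let $\Pi_d$ be the finite set of those $\mu$ that satisfy
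\[ \langle\varpi_i,\mu\rangle<(2g-2)\langle\varpi_i,\check\rho\rangle \]
for all fundamental weights $\varpi_i$. Here $\check\rho$ is half the sum of the positive coroots.

\begin{theo}\label{Thm1}
Every irreducible component $Z$ of $N^d$ determines a canonical element $V_Z\in R(\check G)_d$, with non-negative weight multiplicities, such that
\[ \mult Z=\dim V_Z. \]
The elements $V_Z$ generate $R(\check G)_d$. Those attached to stable components generate exactly the subgroup with basis $\{V^\mu\mid\mu\in\Pi_d\}$.
\end{theo}

There is a unique minuscule representation of $\check G$ with central character $d$, where one-dimensional representations count as minuscule. The greatest common divisor of the dimensions of all representations with central character $d$ is called the \emph{maximal Tits index}. It was computed by Merkurjev \cite{Me}.

\begin{theo}\label{Thm2}
Assume that the adjoint group $G_{\ad}$ is simple.
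\begin{enumerate}[\rm (i)]
\item The smallest multiplicity of a component of $N^d$ is the dimension of the minuscule representation of $\check G$ with central character $d$.
\item The greatest common divisor of the multiplicities is the maximal Tits index.
\end{enumerate}
Both statements also hold if one considers only the stable components.
\end{theo}

Both numbers are $1$ if $d$ is trivial in $\pi_1(G_{\ad})$. Otherwise they are given by the following table, in which $(2n)_2$ is the largest power of $2$ dividing $2n$.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{l|c|c}
G_{\ad} & \text{smallest multiplicity} & \gcd\\ \hline
\mathrm{PGL}_n,\ 0<d<n & \binom nd & n/\gcd(n,d)\\
\mathrm{SO}_{2n+1} & 2n & (2n)_2\\
\mathrm{PSp}_{2n} & 2^n & 2^n\\
\mathrm{PSO}_{2n},\ \text{vector class} & 2n & (2n)_2\\
\mathrm{PSO}_{2n},\ \text{half-spin classes} & 2^{n-1} & 2^{n-1}\\
E_6 & 27 & 27\\
E_7 & 56 & 8
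\end{array}
\]
In particular, $N^d$ has a reduced component if and only if $d$ is trivial in $\pi_1(G_{\ad})$.

Our last result concerns the Mukai system. Its first part describes all multiple fibers. Let $L$ be a base point free line bundle with $L^2>0$ on a K3 surface $S$. Let $v=(0,L,s)$ be a primitive Mukai vector with $s\neq0$, let $M$ be the moduli space of stable sheaves of class $v$ for a $v$-generic polarization, and let $f\colon M\to|L|$ be the support map.

\begin{theo}\label{Thm3}
Let $D=\sum n_iC_i\in|L|$, where the $C_i$ are distinct integral curves.
\begin{enumerate}[\rm (i)]
\item The multiplicities of the components of $f^{-1}(D)$ have the same greatest common divisor as the $n_i$.
\item Suppose that $D=nC$ with $C$ smooth and $n\geq2$. Then the smallest multiplicity in $f^{-1}(D)$ is $\binom nd$, where $0<d<n$ and $d\equiv s\bmod n$.
\end{enumerate}
\end{theo}

These theorems fall short of a closed formula for each individual multiplicity. We also do not decide when $V_Z$ is an actual representation.

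The construction of $V_Z$ views $N^d$ as a limit of fibers over characteristics that split into global one-forms. The components of such a fiber are labelled by coweights, and $V_Z$ records how many sheets with each label converge to $Z$. This degeneration is the classical limit of geometric Eisenstein series, and the Weyl symmetry that we use is the counterpart of their functional equation \cite{BG}. The generators in Theorem \ref{Thm1} come from the generically regular components, which were described in \cite[\S2.10.3]{BD}; see also \cite{Se}.

Section \ref{sec:Hitchin} fixes notation, and Section \ref{sec:split} studies the split fibers. Theorem \ref{Thm1} is proved in Section \ref{sec:proof1}. Section \ref{sec:multiple} contains an additional argument for type $A$, in terms of sheaves on a multiple curve. Theorems \ref{Thm2} and \ref{Thm3} are proved in Sections \ref{sec:proof2} and \ref{sec:proof3}. We work over $\C$.

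\section{The Hitchin system}\label{sec:Hitchin}

Fix a maximal torus and a Borel subgroup $T\subset B\subset G$, with Lie algebras $\ft\subset\fb\subset\fg$. Let $\fn=[\fb,\fb]$ and let $W$ be the Weyl group. The coweight lattice $\Lambda$ of $G$ is the weight lattice of $\check G$, and $\pi_1(G)=\Lambda/Q$ for the coroot lattice $Q$. We write $\Lambda_d\subset\Lambda$ for the coset $d$. Characters identify $R(\check G)_d$ with $\Z[\Lambda_d]^W$. The fundamental weights $\varpi_i$ are taken in the rational span of the simple roots $\alpha_i$. We write $\mu'\leq\mu$ if $\mu-\mu'$ is a sum of positive coroots, and we set
\[ \kappa:=(2g-2)\check\rho\in Q. \]

The Hitchin map is flat, and its fibers have pure dimension $(g-1)\dim G$. For semisimple groups see \cite[\S2.2]{BD} or \cite{Gi}. The general case follows from
\begin{equation}\label{eq:adjoint}
\Mcal^d_G\cong\bigl(\Mcal^{\bar d}_{G_{\ad}}\times_{\Bun_{G_{\ad}}}\Bun^d_G\bigr)\times H^0(C,\mathfrak z\otimes\omega_C),
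\end{equation}
where $\mathfrak z$ is the center of $\fg$ and $\bar d$ is the image of $d$. The map $\Bun^d_G\to\Bun^{\bar d}_{G_{\ad}}$ is smooth and surjective. Hence \eqref{eq:adjoint} also shows that the set of multiplicities of $N^d$ depends only on $G_{\ad}$ and $\bar d$.

The \emph{degree} of a $B$-reduction $E_B$ of $E$ is the coweight $\nu\in\Lambda_d$ such that each character $\xi$ of $B$ gives a line bundle of degree $\langle\xi,\nu\rangle$. A Higgs bundle is stable if $\deg\ad(E_P)<0$ for every reduction $E_P$ to a maximal parabolic subgroup with $\phi\in H^0(\ad(E_P)\otimes\omega_C)$. This is an open condition. If $E_P$ is induced from $E_B$ and $P$ is the $i$-th maximal parabolic, then $\deg\ad(E_P)$ is a positive multiple of $\langle\varpi_i,\nu\rangle$.

We need the usual semicontinuity of the degree.

\begin{lem}\label{lem:semicont}
Let $E$ be a family of $G$-bundles over a discrete valuation ring, with a $B$-reduction of degree $\nu'$ on the generic fiber. It induces a reduction of the special fiber of some degree $\nu\geq\nu'$. If $\nu=\nu'$, the reduction extends to the whole family.
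\end{lem}

\begin{proof}
As $G/B$ is proper, the reduction extends outside finitely many points of the special fiber, and its restriction to the special fiber extends over these points. For a dominant weight $\xi$, the reduction defines a line subbundle of degree $\langle\xi,\nu'\rangle$ in the vector bundle associated with the representation of highest weight $\xi$. Extend it to a subsheaf with flat quotient. On the special fiber we get a subsheaf of the same degree, whose saturation has degree $\langle\xi,\nu\rangle$. Thus $\langle\xi,\nu-\nu'\rangle\geq0$ for all dominant $\xi$, and $\nu-\nu'\in Q$. This means $\nu\geq\nu'$. In the case of equality the subsheaf is a subbundle everywhere. For strictly dominant $\xi$ this subbundle defines the required section of $E/B$.
\end{proof}

\section{Split Higgs bundles}\label{sec:split}

Let $\fa:=H^0(C,\ft\otimes\omega_C)$. The quotient $\ft\to\ft/W$ induces a $W$-invariant map $\fa\to A$. We set
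\[ \Mt:=\Mcal^d\times_A\fa. \]
This stack parametrizes triples $(E,\phi,\lambda)$. It is flat over $\fa$, its fiber over $0$ is $N^d$, and $W$ acts on it through $\lambda$.

\subsection{The weight of a triple}
An element of $\fg$ is regular if its centralizer has dimension $\dim\ft$. We call a triple \emph{regular} if $\phi$ is regular at every point of $C$, and \emph{generically regular} if $\phi$ is regular at some point. Both conditions are open. A $B$-reduction $E_B$ is \emph{adapted} to the triple if $\phi$ is a section of $\ad(E_B)\otimes\omega_C$ whose image in $\ft\otimes\omega_C$ is $\lambda$.

Over the regular locus $\fg^{\rm reg}$, the Grothendieck--Springer resolution is isomorphic to $\fg^{\rm reg}\times_{\ft/W}\ft$, see \cite[\S10]{DG}. Therefore any family of triples has a unique adapted reduction on the open set where $\phi$ is regular. In particular, a generically regular triple over a field has a unique adapted reduction on all of $C$.

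\begin{defn}
The \emph{weight} of a generically regular triple is
\[ \wt(E,\phi,\lambda):=\nu+\kappa\in\Lambda_d, \]
where $\nu$ is the degree of its adapted reduction.
\end{defn}

For $\mu\in\Lambda_d$, let $\Bcal_\mu$ be the stack of generically regular triples together with an adapted reduction of degree $\mu-\kappa$. Let $\fa^\circ\subset\fa$ be the dense open set on which $\alpha(\lambda)\neq0$ for all roots $\alpha$.

\begin{prop}\label{prop:B}
\leavevmode
\begin{enumerate}[\rm (i)]
\item The map $\Bcal_\mu\to\Mt$ is a monomorphism of finite type. Over the locus of regular triples it is an open immersion.
\item The map $\Bcal_\mu\to\fa$ is smooth of relative dimension $(g-1)\dim G$.
\item The regular triples with $\lambda\in\fa^\circ$ form a dense open substack of $\Mt$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Reductions of fixed degree are parametrized by a scheme of finite type. Two adapted reductions of a family agree where $\phi$ is regular. This open set is dense in each fiber, hence schematically dense, so they agree everywhere. A family of regular triples has an adapted reduction, and its degree is locally constant.

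(ii) Let $\fb_E$ and $\fn_E$ be the vector bundles associated with $E_B$. Deformations of $(E_B,\phi)$ relative to $\fa$ are governed by the complex
\[ K^\bullet=\bigl[\fb_E\xrightarrow{\ \ad\phi\ }\fn_E\otimes\omega_C\bigr] \]
in degrees $0$ and $1$. For a regular element $x\in\fb$ we have $[\fb,x]=\fn$ by dimension. So the cokernel of the differential is torsion, and the obstruction space $\mathbb H^2(C,K^\bullet)$ vanishes. Since $\deg\fb_E=\deg\fn_E$, the relative dimension is
\[ \chi(\fn_E\otimes\omega_C)-\chi(\fb_E)=(g-1)(\dim\fn+\dim\fb). \]

(iii) By flatness, it suffices to show that regular triples are dense in the fiber over each $\lambda\in\fa^\circ$. In that fiber, $\phi$ is regular semisimple outside the finite set $\Delta$ of zeros of the forms $\alpha(\lambda)$. So the fiber is covered by the stacks $\Bcal_{\mu,\lambda}$. For $x\in\Delta$, trivialize $\omega_C$ at $x$ and consider the evaluation map
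\[ \Bcal_{\mu,\lambda}\longrightarrow[(\lambda(x)+\fn)/B]. \]
Its obstruction space is $\mathbb H^2(C,K^\bullet(-x))$, which vanishes for the same reason as before. So this map is smooth. Regular elements are dense in $\lambda(x)+\fn$. Hence $\phi(x)$ is regular on a dense open substack of $\Bcal_{\mu,\lambda}$.
\end{proof}

\subsection{The action of the Weyl group}
The shift by $\kappa$ makes the weight equivariant.

\begin{prop}\label{prop:Weyl}
Let $(E,\phi,\lambda)$ be regular with $\lambda\in\fa^\circ$. Then
\[ \wt(E,\phi,w\lambda)=w\cdot\wt(E,\phi,\lambda)\quad\text{for all } w\in W. \]
\end{prop}

\begin{proof}
We may assume that $w$ is the reflection in a simple root $\alpha$. Let $P\supset B$ be the corresponding minimal parabolic subgroup. The reduction adapted to $\lambda$, of degree $\nu$, induces a $P$-bundle $E_P$ and a section $\sigma$ of the ruled surface $E_P/B\to C$.

The homomorphism $P\to\mathrm{PGL}_2$ sends $\phi$ to a Higgs field $\bar\phi$. This field vanishes nowhere, because a regular element lies in only finitely many Borel subalgebras. Locally
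\[ \bar\phi=\begin{pmatrix}a&b\\0&-a\end{pmatrix},\qquad 2a=\alpha(\lambda), \]
where $a$ and $b$ have no common zero and $\sigma=[1:0]$. The second eigenline $\sigma'=[b:-2a]$ is the reduction adapted to $w\lambda$. Let $\nu'$ be its degree. The two sections meet along the divisor of $\alpha(\lambda)$, so $\sigma\cdot\sigma'=2g-2$.

We have $\sigma^2=-\langle\alpha,\nu\rangle$, $\sigma'^2=-\langle\alpha,\nu'\rangle$ and $(\sigma-\sigma')^2=0$. Therefore
\[ \langle\alpha,\nu'-w\nu\rangle=\langle\alpha,\nu'+\nu\rangle=-2(2g-2). \]
All characters of $P$ vanish on $\nu'-w\nu$, so this coweight is proportional to $\check\alpha$. It follows that $\nu'=w\nu-(2g-2)\check\alpha$. As $w\kappa=\kappa-(2g-2)\check\alpha$, we obtain $\nu'+\kappa=w(\nu+\kappa)$.
\end{proof}

\section{Proof of Theorem \ref{Thm1}}\label{sec:proof1}

\subsection{Construction of the character}
Let $Z$ be a component of $N^d$. Choose a smooth chart $U\to\Mcal^d$ of finite type and a generic point $\eta$ of the preimage of $Z$. Let $R$ be the local ring of $U\times_A\fa$ at $(\eta,0)$, and let $\fm\subset R$ be the ideal generated by linear coordinates on $\fa$.

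The ring $R/\fm$ is Artinian of length $\mult Z$. By flatness the coordinates form a regular sequence. So $R$ is Cohen--Macaulay of dimension $\dim\fa$, and the Hilbert--Samuel multiplicity $e(\fm,R)$ equals $\mult Z$. The associativity formula \cite[Theorem 14.7]{Ma} gives
\begin{equation}\label{eq:assoc}
\mult Z=\sum_{\fp}c(\fp),\qquad c(\fp):=\operatorname{length}(R_\fp)\cdot e(\fm,R/\fp),
\end{equation}
where $\fp$ runs through the minimal primes of $R$. By Proposition \ref{prop:B}(iii), each such $\fp$ corresponds to a regular triple with $\lambda\in\fa^\circ$. In particular, it has a weight.

\begin{defn}
The \emph{character} of $Z$ is
\[ \chi_Z:=\sum_\fp c(\fp)\,z^{\wt(\fp)}\in\Z[\Lambda_d]. \]
\end{defn}

The coefficient of $z^\mu$ is the multiplicity of $\fm$ on the schematic closure of the open set of regular triples of weight $\mu$. Schematic closure commutes with flat base change, and lengths at generic points are preserved by smooth maps. Hence $\chi_Z$ does not depend on $U$ or $\eta$.

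The group $W$ acts on $U\times_A\fa$ and fixes the fiber over $0$ pointwise. It therefore acts on $R$ and preserves $\fm$, so $c(w\fp)=c(\fp)$. By Proposition \ref{prop:Weyl} we have $\wt(w\fp)=w\cdot\wt(\fp)$. Thus $\chi_Z$ is $W$-invariant, and we define $V_Z\in R(\check G)_d$ to be the virtual representation with character $\chi_Z$. Its weight multiplicities are non-negative, and $\dim V_Z=\mult Z$ by \eqref{eq:assoc}.

\subsection{Generically regular components}
The following triangularity statement provides the generators.

\begin{prop}\label{prop:triangular}
For every dominant $\mu\in\Lambda_d$ there is a component $Z_\mu$ of $N^d$ with
\[ \chi_{Z_\mu}=z^\mu+\sum_{\mu'<\mu}c_{\mu'}z^{\mu'}. \]
If $\mu\in\Pi_d$, then $Z_\mu$ is stable.
\end{prop}

\begin{proof}
We first check that the fiber $\Bcal_{\mu,0}$ is non-empty. For a $T$-bundle $E_T$ of degree $\mu-\kappa$, the line bundle $\alpha_i(E_T)\otimes\omega_C$ has degree $\langle\alpha_i,\mu\rangle\geq0$. The simple roots are linearly independent, so we can choose $E_T$ such that each of these line bundles has a non-zero section. The sum of these sections is a generically regular nilpotent Higgs field of weight $\mu$.

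By Proposition \ref{prop:B}, the image of $\Bcal_{\mu,0}$ is constructible of the same dimension as $N^d$. It therefore contains the generic point of a component, which we call $Z_\mu$. Let $R$ be the local ring attached to $Z_\mu$ as above. All points of $\Spec R$ are generically regular and specialize to the closed point. By Lemma \ref{lem:semicont}, they have weight at most $\mu$. It remains to compute the coefficient of $z^\mu$.

Consider the monomorphism of finite type
\[ Y:=\Bcal_\mu\times_{\Mt}\Spec R\longrightarrow\Spec R. \]
Let a discrete valuation ring map to $\Spec R$, with generic point in $Y$. Its closed point has weight at least $\mu$ by Lemma \ref{lem:semicont}, hence exactly $\mu$. By the same lemma the adapted reduction extends. So the monomorphism is proper, and $Y$ is a closed subscheme $\Spec R/\fp_0$.

Now $R/\fp_0$ is a local ring of a scheme smooth over $\fa$, and its quotient by $\fm$ is Artinian. Hence it is regular of dimension $\dim\fa$, with maximal ideal generated by $\fm$. Thus $\fp_0$ is a minimal prime and $e(\fm,R/\fp_0)=1$. At $\fp_0$ the triple is regular, so $Y\to\Spec R$ is an open immersion there and $R_{\fp_0}$ is a field. This gives $c(\fp_0)=1$. Every minimal prime of weight $\mu$ lies in $Y$ and therefore equals $\fp_0$.

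Finally, a regular nilpotent element lies in a unique parabolic subalgebra of each type. So for a point of $\Bcal_{\mu,0}$, every parabolic reduction compatible with $\phi$ is induced from the adapted one. The point is therefore stable precisely when $\langle\varpi_i,\mu-\kappa\rangle<0$ for all $i$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{Thm1}]
By Proposition \ref{prop:triangular}, $V_{Z_\mu}$ is the sum of $V^\mu$ and an integral combination of the $V^{\mu'}$ with $\mu'<\mu$. There are only finitely many dominant $\mu'<\mu$. So the $V_{Z_\mu}$ form a basis of $R(\check G)_d$.

If $\mu\in\Pi_d$ and $\mu'\leq\mu$ is dominant, then $\mu'\in\Pi_d$. Hence the three families $V^\mu$, $V_{Z_\mu}$ and $\sum_{\nu\in W\mu}z^\nu$, indexed by $\mu\in\Pi_d$, span the same subgroup. The components $Z_\mu$ occurring here are stable.

Conversely, let $Z$ be any stable component. Then every point of $\Spec R$ is stable. Applying stability to the adapted reductions, we find $\langle\varpi_i,\mu-\kappa\rangle<0$ for each weight $\mu$ of $\chi_Z$. So the dominant weights of $\chi_Z$ lie in $\Pi_d$, and $V_Z$ belongs to this subgroup.
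\end{proof}

\begin{expl}
For $G=\GL_2$, $g=2$ and $d=1$, the set $\Pi_d$ consists of the minuscule coweight alone. So each stable component gives a multiple of the standard representation. The multiplicities $2$ and $8$ are the dimensions of $\C^2$ and $(\C^2)^{\oplus4}$.
\end{expl}

\section{Sheaves on a multiple curve}\label{sec:multiple}

In type $A$ a Weyl orbit can be smaller than the minuscule orbit of the same class, so Theorem \ref{Thm1} alone does not give the smallest multiplicity. We supply the missing bound for the Hitchin and Mukai systems together.

Let $n\geq2$. Let $S$ be either a K3 surface containing $C$, or the ruled compactification of the total space of $\omega_C$ with zero section $C$. In both cases $C$ has normal bundle $\omega_C$, and $\chi(\Ocal_{jC})=j^2(1-g)$. The nilpotent cone parametrizes pure sheaves with Fitting support $nC$ and fixed Euler characteristic $s$, which are required to be stable in the K3 case. In the Hitchin case $s=d+n(1-g)$. In either case we take $0\leq d<n$ with $d\equiv s\bmod n$.

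\begin{lem}\label{lem:Hilb}
The general point of a component of $\Hilb^\ell(nC)$ is a disjoint union of curvilinear subschemes transversal to $C$, of lengths $i_1,\ldots,i_k\leq n$. At any point of this form, $\Hilb^\ell(nC)$ is analytically the product of a smooth germ and a fat point of length $\prod_j\binom n{i_j}$.
\end{lem}

The description of the components is due to Luan \cite{Lu}. The length obtained here agrees with the formula of \cite{HH}; it differs from the one stated in \cite[Theorem 6.19]{Lu}.

\begin{proof}
The scheme $\Hilb^\ell(nC)$ is the zero scheme of a section of a rank $\ell$ bundle on $S^{[\ell]}$. So its components have dimension at least $\ell$. The punctual Hilbert scheme of length $i$ is irreducible of dimension $i-1$ \cite{Br}. Hence the subschemes supported on $C$ form finitely many irreducible strata of dimension $\ell$, indexed by the partitions of $\ell$. Each component is the closure of a stratum, which proves the first claim.

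For the second claim we may assume $k=1$. Choose local coordinates such that $C=\{y=0\}$ and the subscheme has ideal $(x,y^i)$. A neighborhood in $S^{[i]}$ is parametrized by the ideals $(x-a(y),p(y))$, with $\deg a<i$ and $p$ monic of degree $i$. The condition to lie in $nC$ is that $p$ divides $y^n$. Multiplication of monic polynomials of degrees $i$ and $n-i$ is a finite flat map of degree $\binom ni$. The scheme of divisors $p$ of $y^n$ is its fiber over $y^n$, which has a single point.
\end{proof}

\begin{prop}\label{prop:typeA}
Let $Z$ be a component of the nilpotent cone and $\Fcal$ a general sheaf in $Z$.
\begin{enumerate}[\rm (i)]
\item If $\Fcal$ is generically a line bundle on $nC$, then $\mult Z=\prod_j\binom n{i_j}$ for some integers $1\leq i_j\leq n$ with $\sum i_j\equiv d\bmod n$.
\item Otherwise $\mult Z\geq2^{(2n-1)(g-1)}$.
\end{enumerate}
In both cases $\mult Z\geq\binom nd$.
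\end{prop}

For stable Higgs bundles, (i) is due to Hausel and Hitchin \cite{HH}. Part (ii) is a quantitative form of the vanishing order argument in \cite{BF}.

\begin{proof}
(i) Twisting by a line bundle on $S$ changes $s$ by a multiple of $n$. So we may assume that $\Fcal$ is globally generated and $H^1(\Fcal)=0$. A general section of $\Fcal$ then has finite cokernel, that is, it defines a stable pair.

By \cite[Proposition B.8]{PT}, the moduli space of stable pairs on $S$ is the relative Hilbert scheme of points on the universal curve. A subscheme $\xi$ of a curve $D$ corresponds to the sheaf $\mathcal Hom(I_\xi,\Ocal_D)$. Where $H^1$ vanishes, forgetting the section is a smooth map to the stack of sheaves, and it commutes with the support maps. Therefore $\mult Z$ is the multiplicity of a component of $\Hilb^\ell(nC)$, where $\ell=\chi(\Fcal)-\chi(\Ocal_{nC})\equiv d\bmod n$. Now apply Lemma \ref{lem:Hilb}.

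(ii) The fibers of $\Fcal$ at all points of $C$ have dimension at least two. Let $(\Ocal,\mathfrak q)$ be the local ring, at the generic point of $Z$, of the moduli space or of a smooth chart of the stack. Affine coordinates on the base, centered at $nC$, pull back to a system of parameters of $\Ocal$. The quotient by them has length $\mult Z$.

Evaluating the equation of a curve at a point $x\in C$ gives a linear function in these coordinates. Up to a unit, its pullback is the determinant of a presentation matrix of the universal sheaf at $x$. This matrix has corank at least two modulo $\mathfrak q$, so the pullback lies in $\mathfrak q^2$.

Restriction of equations to $C$ surjects onto $H^0(C,\omega_C^n)$. This is clear for the Hitchin system, and follows from $H^1(S,\Ocal_S((n-1)C))=0$ for a K3 surface. We can thus choose the coordinates so that $h^0(\omega_C^n)=(2n-1)(g-1)$ of them pull back to $\mathfrak q^2$. A system of parameters whose members lie in $\mathfrak q^{o_1},\mathfrak q^{o_2},\ldots$ has colength at least $\prod o_j$, see \cite[Theorems 14.9 and 14.10]{Ma}. This gives (ii).

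The product in (i) is the dimension of $\bigotimes_j\bigwedge^{i_j}\C^n$. The weights of this representation include the minuscule orbit of its class, which has $\binom nd$ elements. The bound in (ii) exceeds $2^n$.
\end{proof}

\section{Proof of Theorem \ref{Thm2}}\label{sec:proof2}

Throughout this section $G_{\ad}$ is simple.

\subsection{The smallest multiplicity}
Let $\mu\in\Lambda_d$ be the minuscule dominant coweight. It is minimal among the dominant coweights in $\Lambda_d$, so $V_{Z_\mu}=V^\mu$ by Proposition \ref{prop:triangular}. Moreover $\langle\alpha_i,\mu\rangle\leq1<2g-2$ for all $i$. Thus $\kappa-\mu$ is strictly dominant and $\mu\in\Pi_d$. So the stable component $Z_\mu$ has multiplicity $\dim V^\mu$.

We must show that no component has smaller multiplicity. In type $A$ this follows from \eqref{eq:adjoint} and Proposition \ref{prop:typeA}. In general, Theorem \ref{Thm1} expresses every multiplicity as a non-empty sum of cardinalities of $W$-orbits in $\Lambda_d$. So outside type $A$ it suffices to check that the minuscule orbit is a smallest one. This is clear if $d$ is trivial in $\pi_1(G_{\ad})$. For the other classes we use the standard coordinates on the weights of $\check G$.
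\begin{enumerate}[\rm (a)]
\item In the spin class of $B_n$, or a half-spin class of $D_n$, all coordinates are non-zero. Sign changes alone produce $2^n$, respectively $2^{n-1}$, elements of the orbit.
\item In type $C_n$ with $n\geq2$, a weight with $k\geq1$ non-zero coordinates has at least $2^k\binom nk\geq2n$ conjugates. The same holds in the vector class of $D_n$ with $n\geq4$, except that for $k=n$ the bound is $2^{n-1}\geq2n$.
\item In types $E_6$ and $E_7$, the smallest index of a proper parabolic subgroup of $W$ is $27$ and $56$, respectively.
\end{enumerate}
This proves (i).

\subsection{The greatest common divisor}
For the set of all components, (ii) is immediate from Theorem \ref{Thm1}. For stable components, that theorem identifies the greatest common divisor with $\gcd\{|W\mu|\mid\mu\in\Pi_d\}$. The maximal Tits index is the same expression taken over all dominant $\mu\in\Lambda_d$. The next lemma shows that the two agree and completes the proof.

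\begin{lem}
For every dominant $\mu\in\Lambda_d$ there is $\mu'\in\Pi_d$ such that $|W\mu'|$ divides $|W\mu|$.
\end{lem}

\begin{proof}
Modulo the center, write $\mu$ as a sum of fundamental coweights $\check\varpi_j$, allowing repetitions. Remove non-empty subsums that lie in $Q$ for as long as possible. The result is a dominant $\mu'\in\Lambda_d$ whose stabilizer contains that of $\mu$. Let $k$ be the number of remaining summands. Their partial sums are distinct and non-zero in $\pi_1(G_{\ad})$, so $k<|\pi_1(G_{\ad})|$. If this group is $(\Z/2)^2$, then even $k\leq2$.

If $k=0$, then $\mu'\in\Pi_d$. Otherwise, let $c$ be the Coxeter number and $a$ the largest coefficient of the highest root. In each case $ka<c$:
\[
\begin{array}{c|cccccc}
 & A_{n-1} & B_n,C_n & D_n,\ n\geq4\text{ even} & D_n,\ n\geq5\text{ odd} & E_6 & E_7\\ \hline
k\leq & n-1 & 1 & 2 & 3 & 2 & 1\\
a & 1 & 2 & 2 & 2 & 3 & 4\\
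c & n & 2n & 2n-2 & 2n-2 & 12 & 18
\end{array}
\]
The endomorphism $x\mapsto\sum_{\alpha>0}\langle\alpha,x\rangle\check\alpha$ of the span of the coroots commutes with $W$. It is therefore a scalar, and its trace shows that the scalar is $c$. Hence
\[ c\,\langle\varpi_i,\check\varpi_j\rangle=\sum_{\alpha>0}\langle\alpha,\check\varpi_j\rangle\langle\varpi_i,\check\alpha\rangle\leq a\,\langle\varpi_i,2\check\rho\rangle. \]
Summing over the $k$ summands gives $\langle\varpi_i,\mu'\rangle<\langle\varpi_i,2\check\rho\rangle\leq\langle\varpi_i,\kappa\rangle$.
\end{proof}

\section{Proof of Theorem \ref{Thm3}}\label{sec:proof3}

The variety $M$ is smooth and projective, and $f$ is a Lagrangian fibration, hence flat \cite[\S1]{DEL}, \cite[\S2]{He}. Since $|L|$ has no base points, the universal curve $\Ccal\subset S\times|L|$ is a projective bundle over $S$. In particular, it is smooth.

\begin{proof}[Proof of (i)]
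Let $k=\gcd(n_i)$. As $v$ is primitive, $k$ is prime to $s$. Let $Z$ be a component of $f^{-1}(D)$ of multiplicity $m$. Choose a smooth analytic slice $\Sigma$ transversal to $Z$ at a general point. After shrinking, $f$ restricts to a finite flat map $p\colon\Sigma\to U$ of degree $m$ onto a neighborhood $U$ of $D$ in $|L|$.

A universal sheaf on $S\times\Sigma$ is Cohen--Macaulay and is annihilated by the equation of its Fitting support. Its direct image under $\mathrm{id}\times p$ is thus a maximal Cohen--Macaulay sheaf on the manifold $\Ccal|_U$. So it is locally free, and its rank is $m$. Its restriction $V$ to $D$ has Euler characteristic $ms$. By Riemann--Roch,
\[ ms=\chi(V)=-m\frac{D^2}2+\sum n_i\deg(V|_{C_i}). \]
The right-hand side is divisible by $k$, because the intersection form of $S$ is even. Hence $k$ divides $m$.

Conversely, fix $i$. Choose a smooth curve $\Gamma\subset S$, not contained in $D$, that meets $C_i$ transversally at a general point $x$. Near $(x,D)$, the variety $\Ccal_\Gamma=\Ccal\cap(\Gamma\times|L|)$ is finite of degree $n_i$ over $|L|$. There is a rational map
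\[ \Ccal_\Gamma\dashrightarrow M,\qquad(y,D')\longmapsto\Ocal_{D'}\bigl((s+L^2/2)\,y\bigr). \]
Resolve it, and keep the part lying over the connected component of $\Ccal_\Gamma|_U$ through $(x,D)$, for a small ball $U$. This part maps properly to $f^{-1}(U)$. By Poincar\'e duality it defines an integral cohomology class on $f^{-1}(U)$, whose value on a general fiber is $n_i$. In $f^{-1}(U)$ a general fiber is homologous to $\sum_Z(\mult Z)[Z]$. So $n_i$ is an integral combination of the multiplicities. Their greatest common divisor therefore divides $k$.
\end{proof}

\begin{proof}[Proof of (ii)]
The lower bound is Proposition \ref{prop:typeA}. To attain it, let $\xi_0\subset nC$ be a subscheme with local ideal $(x,y^d)$, where $C=\{y=0\}$. The proper non-zero pure quotients of $I_{\xi_0}\subset\Ocal_{nC}$ are its images $I_j\subset\Ocal_{jC}$ for $0<j<n$. They satisfy
\[ \frac{\chi(I_j)}j=-j(g-1)-\frac{\min(d,j)}j\geq-n(g-1)>-n(g-1)-\frac dn=\frac{\chi(I_{\xi_0})}n. \]
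So $I_{\xi_0}$ is stable.

Let $\xi$ be the disjoint union of $\xi_0$ and $r$ Cartier divisors of $nC$, each with local ideal $(x,y^n)$. Set $\Fcal=\mathcal Hom(I_\xi,\Ocal_{nC})$. Dualizing and twisting by line bundles on $nC$ preserve stability, so $\Fcal$ is stable. For large $r$ we have $H^1(\Fcal)=0$. Since $\chi(\Fcal)=n^2(1-g)+d+nr$, we can also choose $r$ such that a twist of $\Fcal$ by a power of $\Ocal_S(C)$ has Euler characteristic $s$.

As in the proof of Proposition \ref{prop:typeA}, a neighborhood of $\xi$ in the Hilbert scheme of $nC$ is then smooth over $f^{-1}(nC)$. By Lemma \ref{lem:Hilb}, the component through its image has multiplicity $\binom nd\binom nn^r=\binom nd$.
\end{proof}

\end{document}
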